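\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbf R}
\newcommand{\Z}{\mathbf Z}
\newcommand{\C}{\mathbf C}
\newcommand{\cP}{\mathcal P}
\newcommand{\cO}{\mathcal O}
\newcommand{\cS}{\mathcal S}
\newcommand{\cD}{\mathcal D}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Lip}{\operatorname{Lip}}

\title{Homoclinic geodesics and positive entropy\\ on embedded spheres in $\R^{n+1}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $M\subset\R^{n+1}$, $n\ge2$, be a hypersurface diffeomorphic to the sphere. We prove that any sufficiently long hyperbolic closed geodesic of $M$ can be given a transverse homoclinic orbit by adding an arbitrarily small polynomial to the equation of $M$. It follows that the geodesic flow has a horseshoe and positive topological entropy for an open and dense set of such hypersurfaces, in the smooth and in the real-analytic topology. This applies in particular to strictly convex hypersurfaces of every dimension.
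\end{abstract}

\section{Introduction and main results}

Let $n\ge 2$, and let $\cS^r(n)$ be the space of compact $C^r$ hypersurfaces in $\R^{n+1}$ which are diffeomorphic to $S^n$, with the $C^r$ topology. We write an element as $M=\{Q=0\}$, where $\nabla Q\neq0$ on $M$. When $Q$ is perturbed, we keep only the part of the zero set near $M$. For $r=\omega$ we use the real-analytic topology of \cite{Cla}. We need only two of its properties: it is finer than the $C^\infty$ topology, and $Q+\psi\to Q$ when $\psi\to0$ in a finite-dimensional space of polynomials.

The geodesics of $M$ are the solutions on $M$ of
\begin{equation}\label{geo}
\ddot x=-\kappa(\dot x)\,\nabla Q(x),\qquad
\kappa(v)=\frac{Q''(v,v)}{|\nabla Q|^2}.
\end{equation}
A closed geodesic $c$ is \emph{prime} if it is not a multiple cover, and \emph{hyperbolic} if its linearized Poincar\'e map has no eigenvalue of modulus one. In the latter case it has stable and unstable manifolds $W^{\rm s}(c)$, $W^{\rm u}(c)$ of dimension $n$ in the unit tangent bundle. A non-closed geodesic $\gamma$ \emph{connects} $c$ to $c'$ if $\dot\gamma\subset W^{\rm u}(c)\cap W^{\rm s}(c')$. It is \emph{transverse} if these manifolds meet transversally along it, and \emph{homoclinic} if $c=c'$.

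The study of \eqref{geo} on general convex surfaces goes back to Poincar\'e \cite{Poi}. The question whether a typical geodesic flow has a transverse homoclinic orbit has two forms, according to whether one perturbs the metric or the hypersurface. For metrics, Knieper and Weiss \cite{KW} proved $C^\infty$ genericity among positively curved metrics on $S^2$. Contreras and Paternain \cite{CP} proved $C^2$ genericity on $S^2$, and Contreras \cite{Con} extended it to all dimensions. Contreras and Oliveira \cite{CO} found homoclinic orbits for Kupka--Smale metrics on surfaces. Genericity among metrics says nothing about hypersurfaces, whose induced metrics form a very thin family.

For hypersurfaces, Stojanov and Takens \cite{ST} established the generic local properties of closed geodesics. Clarke \cite{Cla} proved that transverse homoclinic orbits occur for an open and dense set of analytic strictly convex surfaces in $\R^3$. In higher dimensions he produced them under the assumption that there is a non-hyperbolic closed geodesic. As far as we know, the case in which all closed geodesics are hyperbolic has remained open for $n\geq3$, even for convex hypersurfaces and in finite smoothness. The recent proof that every Riemannian sphere has infinitely many closed geodesics \cite{OAI} does not address homoclinic orbits. We remove Clarke's assumption for all embedded spheres.

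\begin{theorem}\label{T1}
Let $n\ge2$, and let $3\le r\le\infty$ or $r=\omega$. There is an open and dense subset of $\cS^r(n)$ on which the geodesic flow has a hyperbolic closed orbit with a transverse homoclinic orbit. For these hypersurfaces the topological entropy is positive, and the number of prime closed geodesics of length at most $L$ grows exponentially with $L$.
\end{theorem}

Convex hypersurfaces with positive curvature form an open subset of $\cS^r(n)$, so the theorem holds within that class too. Some hypersurfaces must be excluded. A typical example is the triaxial ellipsoid in $\R^3$, where the invariant manifolds of the hyperbolic principal ellipse coincide.

Theorem \ref{T1} comes from a statement about one prescribed closed geodesic. Put
\[
\rho(M)=\pi\,\inf\{\Lip(u)\mid u:S^n\to M\ \text{is a diffeomorphism}\},
\]
where $S^n$ is the unit sphere. If all principal curvatures of $M$ are at least $k_0>0$, the inverse Gauss map gives $\rho(M)\le\pi/k_0$.

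\begin{theorem}\label{T2}
Let $M=\{Q=0\}\in\cS^\infty(n)$, and let $c$ be a prime hyperbolic closed geodesic of length greater than $7\rho(M)$. Then there are polynomials $\psi$, arbitrarily small on any given compact subset of $\C^{n+1}$, such that the continuation of $c$ on $\{Q+\psi=0\}$ has a transverse homoclinic orbit.
\end{theorem}

\begin{corollary}\label{C3}
For $M$ in a residual subset of $\cS^\infty(n)$, every prime hyperbolic closed geodesic of length greater than $7\rho(M)$ has a transverse homoclinic orbit.
\end{corollary}

We do not treat shorter hyperbolic closed geodesics, or hypersurfaces of other topological types.

The proof has two main ingredients. The first is a periodicity of the filtered loop homology of the sphere, in the spirit of Goresky--Hingston \cite{GH} and Hingston--Rademacher \cite{HR}. It forces other closed geodesics to accompany each high iterate of $c$. A similar use of quantum homology at a hyperbolic orbit is due to Ginzburg and G\"urel \cite{GG}.

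The second ingredient is a deformation of $M$ under which $c$ shrinks faster than any geodesic that spends a long time away from it. This is related to the locking of periodic orbits in ergodic optimization \cite{YH}. A variant of Struwe's monotonicity trick \cite{Str}, compare also Irie \cite{Iri}, then shows that some of the accompanying geodesics leave $c$ only for a bounded time. They converge to connecting orbits, as subharmonics do in \cite{Rab}. The deformation is not monotone on general curves, so the sublevel sets of the energy are not nested. We replace their inclusions by flows that fix the end points of paths.

In Section 2 we review the variational setting and prove the periodicity and the resulting existence theorem. In Section 3 we construct the deformation and prove the main theorems. Section 4 collects the known results that we use.

Homology has coefficients in $\Z/2$. The $m$-th iterate of $c$ is $c^m$, and $c^{-1}$ is $c$ with the opposite orientation. We write $|A|$ for the Lebesgue measure of $A\subset\R$. For a function $q$ on unit vectors and a geodesic $\gamma$, the symbol $\int_\gamma q$ is the integral of $q(\dot\gamma)$ in the unit speed parametrization.

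\section{Review of path spaces and further discussion}

Let $g_*$ be the round metric of $S^n$, and let $g_s$, $s\in I$, be a smooth family of metrics on $S^n$ over a compact interval. We assume that, for some $\rho>0$,
\begin{equation}\label{rho}
g_s\le(\rho/\pi)^2g_*\qquad\text{for all }s\in I,
\end{equation}
and we put $q_s(v)=\frac12(\partial_sg_s)(v,v)$.

The space $\cP=H^1([0,1],S^n)$ carries the complete Hilbert metric induced by $g_*$. The end point map $e(\gamma)=(\gamma(0),\gamma(1))$ is a submersion. Hence
\[
\Lambda^\pm=\{\gamma\in\cP\mid\gamma(1)=\pm\gamma(0)\}
\]
are closed submanifolds of codimension $n$. The free loop space is $\Lambda=\Lambda^+$. Define
\[
F_s(\gamma)=\Big(\int_0^1g_s(\dot\gamma,\dot\gamma)\,dt\Big)^{1/2}.
\]
The non-constant critical points of $F_s$ on $\Lambda$ are the closed geodesics of $g_s$. Those on a fibre of $e$ are geodesic segments. At such a point $F_s(\gamma)$ is the length of $\gamma$, and
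\begin{equation}\label{dF}
\partial_sF_s(\gamma)=\int_\gamma q_s .
\end{equation}

Fix $T\ge20\rho$. For $X\subset\cP$ and $-7\rho\le b\le a\le7\rho$ we write
\[
X_s^a=\{\gamma\in X\mid F_s(\gamma)<T+a\},\qquad H_j(X;s,a,b)=H_j(X_s^a,X_s^b).
\]

\begin{lemma}\label{per}
There are homomorphisms $\Psi:H_{j+2n-2}(\Lambda;s,a,b)\to H_j(\Lambda;s,a,b)$ with the following properties.

\noindent{\rm(i)} Let $\Phi$ be a diffeomorphism of $\cP$ with $e\circ\Phi=e$ which maps $(\cP_s^a,\cP_s^b)$ into $(\cP_{s'}^{a'},\cP_{s'}^{b'})$. Then $\Phi_*\Psi=\Psi\Phi_*$.

\noindent{\rm(ii)} If $a\le3\rho$, the image of the map $H_j(\Lambda;s,a,b)\to H_j(\Lambda;s,a+4\rho,b+4\rho)$ induced by inclusion is contained in the image of $\Psi$.
\end{lemma}

\begin{proof}
The homotopy $\gamma(t)\mapsto\gamma(ut)$, $0\le u\le1$, does not increase $F_s$. It retracts every $\cP_s^a$ onto the constant paths, so $H_*(\cP;s,a,b)=0$. Put $V^\pm=\cP\setminus\Lambda^\pm$. The Gysin sequence \eqref{gysin} now gives isomorphisms
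\[
\partial^\pm:H_j(\Lambda^\pm;s,a,b)\to H_{j+n-1}(V^\pm;s,a,b).
\]
Let $i^\pm$ be induced by the inclusion $\Lambda^\mp\subset V^\pm$, and define
\[
\Psi^\pm=(\partial^\pm)^{-1}i^\pm:H_{j+n-1}(\Lambda^\mp;s,a,b)\to H_j(\Lambda^\pm;s,a,b),
\qquad\Psi=\Psi^+\Psi^-.
\]
Each $\Psi^\pm$ commutes with the maps in (i), which include the inclusions of sublevel sets. This proves (i).

For $\gamma\in V^\pm$ the points $\gamma(1)$ and $\mp\gamma(0)$ are not antipodal. Let $\alpha$ be the minimizing round geodesic from the first to the second. It depends continuously on $\gamma$, and $F_s(\alpha)\le\rho$ by \eqref{rho}. Put $\theta=\rho/(T+\rho)$. Let $\pi^\pm(\gamma)\in\Lambda^\mp$ be the path which runs through $\gamma$ on $[0,1-\theta]$ and through $\alpha$ on $[1-\theta,1]$. If $F_s(\gamma)<T+a$ and $|a|\le7\rho$, then
\[
F_s(\pi^\pm\gamma)^2<\frac{(T+a)^2}{1-\theta}+\frac{\rho^2}{\theta}
=(T+a+\rho)^2+\frac{a^2\rho}{T}\le(T+a+2\rho)^2 .
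\]
Shrink $\alpha$ to its initial point, and then let $\theta$ decrease to $0$. This homotopy joins $\pi^\pm(\gamma)$ to $\gamma$ inside $V^\pm$ and satisfies the same bound.

Hence the map which raises both levels by $2\rho$ on $H_*(V^\pm)$ factors through $i^\pm$. So the corresponding map on $H_*(\Lambda^\pm)$ takes values in the image of $\Psi^\pm$. Using this for both signs gives (ii).
\end{proof}

\begin{definition}
Let $Y=(Y_s)_{s\in I}$ be a bounded smooth family of vector fields on $X=\cP$ or $X=\Lambda$. For $s\ge s'$, its \emph{flow from $s$ to $s'$} is the diffeomorphism $\gamma_0\mapsto\gamma_{s-s'}$ obtained by solving $d\gamma_\tau/d\tau=Y_{s-\tau}(\gamma_\tau)$. The $\tau$-derivative of $F_{s-\tau}(\gamma_\tau)$ is the value at $(s-\tau,\gamma_\tau)$ of the function
\[
\cD Y=dF_s(Y_s)-\partial_sF_s .
\]
We call $Y$ \emph{admissible} if $\cD Y\le\rho/|I|$ wherever $|F_s-T|\le7\rho$.
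\end{definition}

The flow of an admissible family maps $X_s^a$ into $X_{s'}^{a+\rho}$ for $-7\rho\le a\le6\rho$. Admissible families form a convex set. Therefore they all induce the same homomorphism
\begin{equation}\label{cont}
H_j(X;s,a,b)\to H_j(X;s',a+\rho,b+\rho).
\end{equation}

\begin{theorem}\label{var}
Assume \eqref{rho}, and suppose that

\noindent{\rm(a)} $c_s$ is a smooth family of prime hyperbolic closed geodesics of $g_s$, all of the same length $\ell>7\rho$;

\noindent{\rm(b)} $\int_\gamma q_s\ge-C_0$ for every geodesic segment $\gamma$ of every $g_s$;

\noindent{\rm(c)} $0<(C_0+1)|I|\le\rho$.

\noindent Then there are $s_j\in I$ and closed geodesics $\gamma_j$ of $g_{s_j}$, which are not iterates of $c_{s_j}^{\pm1}$, whose lengths tend to infinity, and for which $\int_{\gamma_j}q_{s_j}$ is bounded above.
\end{theorem}

\begin{proof}
Suppose not. Put $R=60\rho/|I|$ and $T=m\ell$. Let $\cO_s\subset\Lambda$ be the union of the two circles of time translates of $c_s^{m}$ and $c_s^{-m}$. Since $\ell>7\rho$, no other iterate of $c_s^{\pm1}$ has length in $[T-7\rho,T+7\rho]$. By \eqref{dF} we can thus fix $m$ so large that $T\geq20\rho$ and
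\begin{equation}\label{fast}
\partial_sF_s\ge R+1\quad\text{at all critical points of $F_s|_\Lambda$ outside $\cO_s$ with }|F_s-T|\le7\rho .
\end{equation}
The two circles are non-degenerate and have a common index $k$, which is independent of $s$.

\medskip\noindent\emph{Step 1. Choice of parameters.}
We claim that for almost every $s$ the critical set of $F_s|_\Lambda$ at the level $T$ is exactly $\cO_s$. Take $N$ so large that $T/N$ is less than the injectivity radius of every $g_s$. Consider the smooth function
\[
\mathcal E(s,x_1,\dots,x_N)=N\sum_{i\in\Z/N}\dist_{g_s}(x_i,x_{i+1})^2
\]
on sequences whose consecutive points are closer than that radius. A closed geodesic of length $T$ outside $\cO_s$ gives a critical point of $\mathcal E(s,\cdot)$ with value $T^2$. At this point $\partial_s\mathcal E>0$ by \eqref{fast}. So it is a critical point of the function $s$ on the manifold $\{\mathcal E=T^2,\ \partial_s\mathcal E>0\}$, and the claim follows from Sard's theorem.

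Choose five such parameters $s_0>\dots>s_4$ with $s_i-s_{i+1}\ge|I|/8$. Let $\xi_0$ be a negative disc at $\cO_{s_0}$, in the sense of Lemma \ref{morse}. Choose $\epsilon\in(0,\rho)$ so small that $\partial\xi_0\subset\Lambda_{s_0}^{-\epsilon}$, and that $T$ is the only critical value of each $F_{s_i}|_\Lambda$ in $[T-\epsilon,T+\epsilon]$. This is possible by the Palais--Smale condition, because $\cO_{s_i}$ is isolated in the critical set. Lemma \ref{morse} gives
\begin{equation}\label{loc}
H_j(\Lambda;s_i,\epsilon,-\epsilon)=0\qquad\text{for }j\ne k,k+1 .
\end{equation}

\medskip\noindent\emph{Step 2. Two admissible families.}
Let $\chi\geq0$ be a smooth function supported in $(-8\rho,8\rho)$ and equal to $1$ on $[-7\rho,7\rho]$. On $\cP$ put
\[
Y^1_s=-K\chi(F_s-T)\nabla^eF_s ,
\]
where $\nabla^e$ is the gradient along the fibres of $e$. By (b) and \eqref{dF}, the set
\[
\{(s,\gamma)\mid\ |F_s-T|\le7\rho,\ -\partial_sF_s\ge C_0+1\}
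\]
contains no zero of $\nabla^eF_s$. By Lemma \ref{PS}, $\|\nabla^eF_s\|$ has a positive lower bound on it, while $\partial_sF_s$ is bounded there. So $Y^1$ is admissible for large $K$, by (c). Its flow commutes with $e$, and its restriction to $\Lambda$ is admissible.

On $\Lambda$ choose a bounded smooth family $Z_s$ whose flow carries the circles $\cO_s$ along. That is, we extend $-\partial_sc_s^{\pm m}$ and its time translates from $\cO_s$ to $\Lambda$. Differentiating the identities $F_s=T$ and $dF_s=0$ along the family $\cO_s$ shows that $\cD Z$ and its differential vanish on $\cO_s$. Thus near $\cO_s$, uniformly in $s$,
\[
|\cD Z|\le\text{const}\cdot\dist(\cdot,\cO_s)^2\le\text{const}\cdot\|\nabla F_s\|^2 .
\]
Let $\mathcal N\subset\{|F_s-T|<\epsilon\}$ be an open neighbourhood of $\bigcup_s\{s\}\times\cO_s$ on which this holds. Outside $\mathcal N$, in the region $|F_s-T|\le7\rho$, we have $\cD Z=-\partial_sF_s\le-R-1$ at every critical point. By Lemma \ref{PS}, $\|\nabla F_s\|$ has a positive lower bound on the part of this region outside $\mathcal N$ where $\cD Z\ge-R$. Hence, for large $K$, the family
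\[
Y^2_s=Z_s-K\chi(F_s-T)\nabla F_s
\]
satisfies
\begin{equation}\label{Y2}
\cD Y^2\le0\ \text{ if }|F_s-T|\le7\rho,\qquad
\cD Y^2\le-R\ \text{ if }\epsilon\le|F_s-T|\le7\rho .
\end{equation}
In particular it is admissible.

Let $h_{ij}$ be the flow of $Y^2$ from $s_i$ to $s_j$. Since $R(s_i-s_{i+1})>7\rho$, we obtain from \eqref{Y2}
\begin{equation}\label{push}
h_{i,i+1}(\Lambda_{s_i}^{6\rho})\subset\Lambda_{s_{i+1}}^{\epsilon},\qquad
h_{i,i+1}(\Lambda_{s_i}^{-\epsilon})\subset\Lambda_{s_{i+1}}^{-6\rho}.
\end{equation}
Put $\xi_i=h_{0i}\circ\xi_0$. Its centre lies on $\cO_{s_i}$, and
\[
F_{s_i}\circ\xi_i\le\max\{F_{s_0}\circ\xi_0,\ T-7\rho\}.
\]
So $\xi_i$ is a negative disc at $\cO_{s_i}$. For $i\ge1$ its boundary lies in $\Lambda_{s_i}^{-6\rho}$.

\medskip\noindent\emph{Step 3. The contradiction.}
The disc $\xi_1$ defines a class in $H_k(\Lambda;s_1,\rho,-6\rho)$. By Lemma \ref{per}(ii), its image in $H_k(\Lambda;s_1,5\rho,-2\rho)$ equals $\Psi w$ for some
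\[
w\in H_{k+2n-2}(\Lambda;s_1,5\rho,-2\rho).
\]
By \eqref{push}, the map $h_{13}=h_{23}h_{12}$ factors as
\[
(\Lambda_{s_1}^{5\rho},\Lambda_{s_1}^{-2\rho})\to(\Lambda_{s_2}^{\epsilon},\Lambda_{s_2}^{-\epsilon})\to(\Lambda_{s_3}^{6\rho},\Lambda_{s_3}^{-\rho}).
\]
Since $k+2n-2\ge k+2$, \eqref{loc} gives $(h_{13})_*w=0$.

Let $\Phi$ be the flow of $Y^1$ from $s_1$ to $s_3$. The maps $\Phi$ and $h_{13}$ induce the same homomorphism \eqref{cont}. By Lemma \ref{per}(i), in $H_k(\Lambda;s_3,6\rho,-\rho)$ we have
\[
[\xi_3]=(h_{13})_*\Psi w=\Phi_*\Psi w=\Psi\Phi_*w=\Psi(h_{13})_*w=0 .
\]
Applying $h_{34}$ and \eqref{push}, we find $[\xi_4]=0$ in $H_k(\Lambda;s_4,\epsilon,-\epsilon)$. This contradicts Lemma \ref{morse}.
\end{proof}

\section{Proofs of Theorems 1.1 and 1.2}

Let $M=\{Q=0\}$ be smooth, and let $c$ be a prime hyperbolic closed geodesic of length $\ell$. Given a smooth function $\psi$, we identify $M_s=\{Q+s\psi=0\}$ with $M$ as a normal graph. Let $\tilde g_s$ be the induced metric. At $s=0$ the graph moves with velocity $-\psi\nabla Q/|\nabla Q|^2$, so
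\begin{equation}\label{first}
\tfrac12\,\partial_s\tilde g_s(v,v)\big|_{s=0}=-\psi\,\kappa(v).
\end{equation}
Let $c_s$ be the continuation of $c$, and let $\ell_s$ be its length. We normalize by
\[
g_s=(\ell/\ell_s)^2\,\tilde g_s ,
\]
and put $q_s=\frac12\partial_sg_s$ as before. Then $c_s$ has $g_s$-length $\ell$, and so $\int_{c_s}q_s=0$. On the unit tangent bundle of $g_s$, let $\phi_s^t$ be the geodesic flow and $d_s$ the distance to the union of the orbits of $c_s$ and $c_s^{-1}$. The constants $\delta_0$ and $C_1$ below are those of Lemma \ref{hyp}.

\begin{lemma}\label{lock}
There are a polynomial $\psi$ and constants $s_*,C_0>0$ and $0<\delta\le\delta_0/2$ such that, for $0\le s\le s_*$, every unit speed geodesic segment $\gamma$ of $g_s$ satisfies
\begin{equation}\label{H}
\int_\gamma q_s\ \ge\ \frac14\,\big|\{t\mid d_s(\dot\gamma(t))\ge\delta\}\big|-C_0 .
\end{equation}
\end{lemma}

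\begin{proof}
We first construct a smooth function. A closed curve is not a straight line. So by \eqref{geo} there is a short embedded arc $c(J)$ on which $\kappa(\dot c)\neq0$ and whose closure meets no other branch of $c$. Take Fermi coordinates $(x,y)\in J\times\R^{n-1}$ along it. Choose $\chi\in C^\infty_c(J)$ with $\int\chi\,\kappa(\dot c)\,dx=\ell$. Choose a smooth $\beta$ supported in the unit ball with $\beta(0)=1$. For small $w>0$ put
\[
\psi_w=\chi(x)\beta(y/w).
\]
For this function \eqref{first} gives $\partial_s\ell_s|_{s=0}=-\ell$, and hence $q_0=1-\psi_w\kappa$. Define
\[
\bar q_s=\frac1\ell\int_0^\ell q_s\circ\phi_s^t\,dt .
\]
For any $\psi$, this function vanishes where $d_s=0$.

In this paragraph $C$ denotes various constants independent of $w$ and of the large number $K$. We have $|\psi_w\kappa|\le C$ and $\Lip(\bar q_0)\le C/w$. Let $\gamma$ be a geodesic with $d_0(\dot\gamma(0))\ge Kw/2$. Then $d_0(\dot\gamma)\ge Kw/C$ on $[0,\ell]$. Suppose that $\gamma(t)$ is in the support of $\psi_w$. Then $|y(t)|\le w$ and $|y(t)|+|\dot y(t)|\ge Kw/C$. For large $K$ this gives
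\[
|\dot y(t)|\ge Kw/C\ge|y(t)| .
\]
Because the axis $y=0$ is a geodesic, the geodesic equation yields $|\ddot y|\le C(|y|+|\dot y|)$. So there is $\tau>0$, independent of $w$ and $K$, such that
\[
|y(t+u)-y(t)|\ge\tfrac12|\dot y(t)|\,u\qquad\text{for }0\le u\le\tau .
\]
It follows that $\gamma$ spends a time at most $C/K$ in the support during $[t,t+\tau]$. The same bound, with a larger $C$, holds for $[0,\ell]$.

We can therefore fix $K$ and a constant $B$ such that, for all small $w$ and for $\delta=Kw$,
\[
\bar q_0\ge\tfrac34\ \text{ on }\{d_0\ge\delta/2\},\qquad\Lip(\bar q_0)\le B/\delta .
\]
Now fix $w$ so small that $\delta\le\delta_0/2$ and $\log(\delta_0/\delta)\ge16C_1^2B$. Let $\psi$ be a polynomial sufficiently $C^1$-close to $\psi_w$ on $M$. By \eqref{first} and continuity, there is $s_*>0$ such that Lemma \ref{hyp} applies to $g_s$ and
\begin{equation}\label{qbar}
\bar q_s\ge\tfrac12\ \text{ on }\{d_s\ge\delta\},\qquad|\bar q_s|\le(2B/\delta)\,d_s
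\qquad(0\le s\le s_*).
\end{equation}

Let $\gamma$ be a geodesic segment of $g_s$. Put $d(t)=d_s(\dot\gamma(t))$ and $\vartheta=|\{d\ge\delta\}|$. Call a component of $\{d<\delta_0\}$ a \emph{visit} if it meets $\{d<\delta\}$. Every visit except possibly the first begins with $d=\delta_0$. By Lemma \ref{hyp}(ii), it then contains an interval of length $C_1^{-1}\log(\delta_0/\delta)$ on which $d\ge\delta$. So the number $N$ of visits satisfies
\[
N\le1+\frac{C_1\vartheta}{\log(\delta_0/\delta)} .
\]
In each visit, apply Lemma \ref{hyp}(iii) between the first and the last time at which $d\le\delta$. This gives $\int_{\{d<\delta\}}d\,dt\le2C_1\delta N$. From \eqref{qbar} we obtain
\[
\int_\gamma\bar q_s\ge\frac\vartheta2-4C_1BN\ge\frac\vartheta4-4C_1B .
\]
Finally $|\int_\gamma(q_s-\bar q_s)|\le2\ell\max|q_s|$, and \eqref{H} follows.
\end{proof}

By a \emph{cycle at $c$} we mean either one geodesic homoclinic to $c$, or a pair of geodesics connecting $c$ to $c^{-1}$ and $c^{-1}$ to $c$.

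\begin{lemma}\label{cycle}
For the family of Lemma \ref{lock}, let $s_j\to s$ in $[0,s_*]$. Let $\gamma_j$ be closed geodesics of $g_{s_j}$ which are not iterates of $c_{s_j}^{\pm1}$. Suppose that their lengths $L_j$ tend to infinity and that $\int_{\gamma_j}q_{s_j}$ is bounded above. Then $g_s$ has a cycle at $c_s$.
\end{lemma}

\begin{proof}
Let $A_j\subset\R/L_j\Z$ be the set of times at which $d_{s_j}(\dot\gamma_j)\ge\delta_0$. It is non-empty by the remark after Lemma \ref{hyp}. Each of its points is the centre of an interval of fixed length on which $d_{s_j}(\dot\gamma_j)\ge\delta$. By \eqref{H}, $A_j$ is therefore covered by a bounded number of unit intervals.

After passing to a subsequence, we find $p\ge1$, $D>0$ and cyclically ordered points $t_j^1,\dots,t_j^p\in A_j$ with two properties. First, $A_j$ lies within distance $D$ of these points. Second, the $p$ arcs between consecutive points have lengths tending to infinity. On the arc that follows $t^i_j$, away from the $D$-neighbourhoods of its ends, $\dot\gamma_j$ stays in the part of $\{d_{s_j}\le\delta_0\}$ that surrounds $c_{s_j}^{\sigma_i}$, for some $\sigma_i=\pm1$. We may assume that $\sigma_i$ does not depend on $j$, and that $\gamma_j(t^i_j+\cdot)$ converges to a geodesic $\gamma^i$ of $g_s$.

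We have $d_s(\dot\gamma^i(0))\ge\delta_0$, and $d_s(\dot\gamma^i(t))\le\delta_0$ for $|t|>D$. Hence $\gamma^i$ connects $c_s^{\sigma_{i-1}}$ to $c_s^{\sigma_i}$, with $i$ taken modulo $p$. If the signs are not all equal, there are connections in both directions. If they are all equal, then $\gamma^1$ or its reverse is homoclinic to $c_s$.
\end{proof}

The next lemma is a version for hypersurfaces of the usual splitting of separatrices; compare \cite{Don,Cla}.

\begin{lemma}\label{trans}
Suppose that a smooth hypersurface $M=\{Q=0\}$ has a cycle at $c$. Then there is a finite-dimensional space of polynomials containing arbitrarily small elements $\psi$ for which $\{Q+\psi=0\}$ has a cycle of transverse geodesics at the continuation of $c$.
\end{lemma}

\begin{proof}
Let $\gamma$ be a geodesic of the cycle. It is not closed, and no geodesic is its own reverse. Hence it meets itself and $c$ at only countably many times. The reverse of a connection from $c$ to $c^{-1}$ again goes from $c$ to $c^{-1}$. So if the cycle has a second geodesic, then $\gamma$ also meets that one at only countably many times.

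Let $W^{\rm u}$ and $W^{\rm s}$ be the two invariant manifolds containing $\dot\gamma$. They are Lagrangian in $T^*M$, and their tangent spaces along $\gamma$ fail to be transverse to the fibres only at isolated times. Moreover $\kappa(\dot\gamma)\ne0$ on a non-empty open set of times, because $\gamma$ is bounded. Choose a time $t_0$ in this set which avoids all the exceptional times above.

The geodesics of the cycle converge to the image of $c$ at both ends. So a small neighbourhood $U$ of $\gamma(t_0)$ is disjoint from $c$ and meets the cycle in a single arc. Over $U$, the sheets of $W^{\rm u}$ and $W^{\rm s}$ through $\dot\gamma$ are the graphs of $df^{\rm u}$ and $df^{\rm s}$, where $|df^{\rm u}|=|df^{\rm s}|=1$. Let $D\subset U$ be a small $(n-1)$-disc orthogonal to $\gamma$ at a time slightly later than $t_0$, with a coordinate $z$ centred on $\gamma$. Put
\[
f=(f^{\rm u}-f^{\rm s})|_D ,
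\]
so that $df(0)=0$.

For small $\psi$ the same construction on $\{Q+\psi=0\}$, identified with $M$, gives a function $f_\psi$ up to an additive constant. The section of the unit cotangent bundle over $D$ is identified, near $\gamma$, with an open subset of $T^*D$. So a non-degenerate critical point of $f_\psi$ gives a transverse connection. By the stable manifold theorem with parameters, the map
\[
\mathcal J(\psi)=\big(df_\psi(0),\,d^2f_\psi(0)\big)\in\R^{n-1}\times\operatorname{Sym}(n-1)
\]
is $C^1$ near $0$ in the space of $C^\nu$ functions, for $\nu$ large. If the cycle has two geodesics, we let $\mathcal J$ be the product of the two maps.

We claim that $d\mathcal J(0)$ is onto. Use the gradient lines of $f^{\rm u}$ as coordinates $(t,z)$ in $U$, and consider
\[
\psi=-\frac{\chi(t)P(z)}{\kappa(\nabla f^{\rm u})}.
\]
Here $\chi$ has integral $1$ and is supported close to $t_0$, and $P$ is supported close to $z=0$. This perturbation does not change the sheet of $W^{\rm s}$ over $D$, nor the sheet of $W^{\rm u}$ before the support of $\psi$. It does not affect the other geodesic of the cycle either. Differentiate the eikonal equation and use \eqref{first}. The first variation $\dot f^{\rm u}$ then satisfies
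\[
\partial_t\dot f^{\rm u}=-\psi\,\kappa(\nabla f^{\rm u})=\chi(t)P(z).
\]
So the first variation of $f$ is $P$ up to a constant. The $2$-jet of $P$ is arbitrary, which proves the claim.

Polynomials are dense in $C^\nu$ on a compact neighbourhood of $M$. Hence $\mathcal J$ restricts to a submersion at $0$ on some finite-dimensional space of polynomials. There it takes every value near $\mathcal J(0)$. In particular, for arbitrarily small $\psi$, it takes values whose first derivatives vanish and whose Hessians are non-degenerate.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
Choose a diffeomorphism $u:S^n\to M$ and a number $\rho$ with $\pi\Lip(u)<\rho<\ell/7$. Let $\psi$ be the polynomial of Lemma \ref{lock}, and transport the metrics $g_s$ to $S^n$ by $u$. For every sufficiently short interval $I=[0,s']$, condition \eqref{rho} and hypothesis (c) of Theorem \ref{var} hold. Hypothesis (a) holds by our normalization, and (b) follows from \eqref{H}.

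By Theorem \ref{var} and Lemma \ref{cycle}, there is $s\in I$ such that $g_s$ has a cycle at $c_s$. The metric induced on $\{Q+s\psi=0\}$ is a constant multiple of $g_s$, so it has this cycle as well. By Lemma \ref{trans}, a further arbitrarily small polynomial makes the cycle transverse. If the cycle consists of two geodesics, Theorem \ref{smale} turns it into a transverse homoclinic orbit. Since $s'$ is as small as we like, the theorem follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
A $C^3$-small change of $Q$ is a $C^1$-small change of the flow of \eqref{geo}. So the set in question is open by Theorem \ref{smale}, which also gives the statements on entropy and growth.

Analytic hypersurfaces are dense in each $\cS^r(n)$. It therefore suffices to approximate a given $M\in\cS^\omega(n)$ in the analytic topology. If $M$ has a non-hyperbolic closed geodesic, Theorem \ref{clarke} does this.

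Otherwise $M$ has infinitely many prime closed geodesics by Theorem \ref{hing}. Closed geodesics of bounded length form a compact set, and hyperbolic ones are isolated in it. Hence only finitely many have length at most $7\rho(M)$. We apply Theorem \ref{T2} to a longer one. Its proof consists of two successive arbitrarily small perturbations, each in a finite-dimensional space of polynomials. So the resulting hypersurface can be placed in any given neighbourhood of $M$ in the analytic topology.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C3}]
The function $\rho$ is upper semicontinuous, and a hyperbolic closed geodesic has a locally unique continuation. The space $\cS^\infty(n)$ is second countable. So there are countably many open sets $\mathcal U_i$, each carrying a continuous family of prime hyperbolic closed geodesics of length greater than $7\rho(M)$, such that every such geodesic occurs in one of the families.

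By Theorems \ref{T2} and \ref{smale}, the $i$-th family has a transverse homoclinic orbit on an open and dense subset $\mathcal V_i$ of $\mathcal U_i$. The sets $\mathcal U_i\setminus\mathcal V_i$ are nowhere dense, and the complement of their union is the required residual set.
\end{proof}

\section{Appendix: Morse theory and hyperbolic closed geodesics}

We collect here the known facts used above. The notation is that of Section 2.

\begin{lemma}[cf.\ \cite{Kli}]\label{PS}
The energy is smooth on $I\times\cP$. On sets where $F_s$ is bounded and bounded away from $0$, the quantities $\|\nabla F_s\|$ and $\partial_sF_s$ are bounded. A sequence $(s_j,\gamma_j)$ in such a set has a convergent subsequence if $\nabla^eF_{s_j}(\gamma_j)\to0$. The same holds if $\gamma_j\in\Lambda$ and the gradients of $F_{s_j}|_\Lambda$ tend to $0$.
\end{lemma}

This is the Palais--Smale condition. It is uniform in $s$ and in the end points, because these range over compact sets.

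Let $c$ be a hyperbolic closed geodesic of $g_s$. Then $c^m$ and $c^{-m}$ give a non-degenerate critical manifold $\cO$ of $F_s|_\Lambda$. It consists of two circles with the same index $k$ and the same value $T$. A \emph{negative disc} at $\cO$ is a smooth map $\xi:D^k\to\Lambda$ such that $\xi(0)\in\cO$, the Hessian of $F_s\circ\xi$ at $0$ is negative definite, and $F_s\circ\xi<T$ away from $0$.

\begin{lemma}[cf.\ \cite{Kli}]\label{morse}
Near $\cO$ we have $\|\nabla F_s\|\ge\text{\rm const}\cdot\dist(\cdot,\cO)$, uniformly in compact families. Suppose that $\cO$ is the whole critical set with values in $[T-\epsilon,T+\epsilon]$. Then $H_j(\Lambda;s,\epsilon,-\epsilon)=0$ for $j\ne k,k+1$. Moreover, every negative disc with boundary in $\Lambda_s^{-\epsilon}$ represents a non-zero class in degree $k$.
\end{lemma}

Indeed, this homology equals $H_*(\Lambda_s^0\cup\cO,\Lambda_s^0)$, which by the Morse--Bott lemma is the homology of the Thom space of the negative bundle. By excision the class of $\xi$ depends only on its germ at $0$. That germ projects diffeomorphically to a fibre of the negative bundle.

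Next let $W'\subset W$ be open subsets of $\cP$, and let $X=\Lambda^\pm$. Excision and the Thom isomorphism for the closed submanifold $X$ give the exact Gysin sequence (cf.\ \cite{GH})
\begin{equation}\label{gysin}
\cdots\to H_{j+n}(W,W')\to H_j(W\cap X,W'\cap X)\xrightarrow{\ \partial\ }H_{j+n-1}(W\setminus X,W'\setminus X)\to\cdots .
\end{equation}
It is natural for open inclusions and for diffeomorphisms commuting with $e$.

\begin{lemma}\label{hyp}
Let $c$ be a hyperbolic closed geodesic of a smooth metric $g$. There are $\delta_0>0$ and $C_1\ge1$ such that the following holds for every metric $C^\infty$-close to $g$. Let $\phi^t$ be its geodesic flow, and let $d$ be the distance to the orbits of the continuations of $c$ and $c^{-1}$.

\noindent{\rm(i)} The set $\{d\le\delta_0\}$ is the disjoint union of closed neighbourhoods of the two orbits.

\noindent{\rm(ii)} $d(\phi^tv)\le e^{C_1|t|}d(v)$ for all $v$ and $t$.

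\noindent{\rm(iii)} If $d(\phi^tv)\le\delta_0$ on $[t',t'']$, then
\[
\int_{t'}^{t''}d(\phi^tv)\,dt\le C_1\big(d(\phi^{t'}v)+d(\phi^{t''}v)\big).
\]
\end{lemma}

\begin{proof}
Part (i) is clear, and (ii) is Gronwall's inequality. For (iii), take adapted stable and unstable coordinates $(a,b)$ on a small Poincar\'e section. There are $\lambda<1$ and $\eta<(1-\lambda)/2$ such that consecutive returns satisfy
\[
|a_{j+1}|\le\lambda|a_j|+\eta(|a_j|+|b_j|),\qquad
|b_j|\le\lambda|b_{j+1}|+\eta(|a_j|+|b_j|).
\]
Summing over $j$ bounds $\sum_{j=0}^N(|a_j|+|b_j|)$ by a constant times $|a_0|+|b_N|$. Together with (ii) this gives (iii).
\end{proof}

By (ii) and (iii), an orbit which stays in $\{d\le\delta_0\}$ for all large positive, or all large negative, times converges in that direction to one of the two closed orbits. An orbit which stays there for all times is one of them.

\begin{theorem}[cf.\ \cite{KH}]\label{smale}
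For $C^1$ flows, a transverse cycle between two hyperbolic closed orbits gives each of them a transverse homoclinic orbit. A transverse homoclinic orbit persists under $C^1$-small perturbations. It implies the existence of a horseshoe, and hence positive topological entropy and exponential growth of the number of prime closed orbits.
\end{theorem}

\begin{theorem}[Clarke \cite{Cla}]\label{clarke}
Let $M\subset\R^{n+1}$, $n\ge2$, be a closed real-analytic hypersurface with a non-hyperbolic closed geodesic. Then there are hypersurfaces arbitrarily close to $M$ in the real-analytic topology whose geodesic flows have a hyperbolic closed orbit with a transverse homoclinic orbit.
\end{theorem}

\begin{theorem}[Hingston \cite{Hin}]\label{hing}
If all closed geodesics of a Riemannian metric on $S^n$, $n\ge2$, are hyperbolic, then it has infinitely many prime closed geodesics.
\end{theorem}

\end{document}
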